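\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\makeatletter\let\c@equation\c@theorem\makeatother
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\title{Typical collapse of Ricci-flat K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the Ricci-flat metrics on a K3 surface as their classes tend to a Lebesgue-typical nef class of square zero. On every K3 surface of Picard number less than $20$, the eigenvalues of the metric decay like $\ve^{(1\pm\chi)/2}$ with $0<\chi<0.934$, the curvature equidistributes, and all closed positive currents in the limit class are singular.
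\end{abstract}

\maketitle

\section{Introduction}

Yau's theorem \cite{Yau} puts a unique Ricci-flat metric in each K\"ahler class of a K3 surface. What these metrics do when the class tends to the boundary of the K\"ahler cone is the main question of the survey \cite{Tos}, which also recounts its history. If the limit class has positive square, they converge smoothly away from finitely many curves. If it is rational of square zero, it defines an elliptic fibration and the metrics collapse onto the base. For fibrations with $24$ nodal fibers, Gross--Wilson \cite{GW} give a precise model: one eigenvalue of the metric stays of size $1$, the other has size $\ve$, and the curvature concentrates at the singular fibers.

Almost all classes of square zero are irrational, and for these there is no fibration. Filip--Tosatti \cite{FT1} showed, using eigenclasses of automorphisms, that smooth convergence can then fail. They later proved that irrational divisor classes on suitable projective K3 surfaces contain a unique closed positive current, and that the surface collapses to a point \cite{FT3}. Sibony--Soldatenkov--Verbitsky \cite{SSV} proved uniqueness of the current for strongly irrational classes, and Fu--Ouyang \cite{FO} give examples both with and without uniqueness.

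These results concern weak limits. They do not give the size of the metric tensor or the location of its curvature. Our aim is to determine both, for almost every limit class on a given surface.

\subsection{Main statements}
Let $X$ be a K3 surface, $\vol$ the probability measure defined by its holomorphic $2$-form, and $\kappa$ a K\"ahler class with $\kappa^2=1$. The classes $\eta\in H^{1,1}(X,\bR)$ with $\eta^2=0$ and $\eta\cdot\kappa=1$ form a round $18$-sphere, and ``almost every $\eta$'' refers to its Lebesgue measure. All these classes are nef if $X$ has no $(-2)$-curves. If $X$ is projective of Picard number less than $20$, the nef ones include the nonempty open set of those whose N\'eron--Severi component is ample.

For $\eta$ nef and $\ve>0$, let $\omega_\ve$ be the Ricci-flat metric in $\eta+\ve\kappa$. Let $\sigma_\ve^+\ge\sigma_\ve^-$ be its eigenvalues relative to a fixed Hermitian metric.

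\begin{theorem}\label{rates}
Let $X$ be any K3 surface of Picard number less than $20$. There is a constant $\chi$ with $0<\chi<0.934$ such that, for almost every nef $\eta$,
\[
\frac{\log\sigma_\ve^{+}}{\log\ve}\longrightarrow\frac{1-\chi}{2},\qquad
\frac{\log\sigma_\ve^{-}}{\log\ve}\longrightarrow\frac{1+\chi}{2}
\qquad\text{in }L^1(X,\vol)\text{ as }\ve\to0 .
\]
The constant depends only on the lattice $H^2(X,\bZ)$ together with its sublattice of classes of type $(2,0)+(0,2)$.
\end{theorem}

In particular one universal constant serves all surfaces for which this sublattice is zero, such as the very general projective K3 surface of each degree. Elliptic collapse corresponds to $\chi=1$, and uniform shrinking would correspond to $\chi=0$. Typical collapse lies strictly between the two.

\begin{corollary}\label{singular}
For $X$ as above and almost every nef $\eta$, every closed positive current in $\eta$ is singular with respect to Lebesgue measure.
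\end{corollary}

The second Chern form $c_2(\omega_\ve)$ is a constant multiple of the curvature energy $|\mathrm{Rm}|^2\vol$, and has mass $24$. In contrast with the elliptic case, it spreads out evenly.

\begin{theorem}\label{curvature}
For $X$ as above, almost every nef $\eta$, and every $\varphi\in L^\infty(X)$,
\[
\lim_{\delta\to0}\frac1{|\log\delta|}\int_\delta^1\left|\int_X\varphi\,c_2(\omega_\ve)-24\int_X\varphi\,d\vol\right|\frac{d\ve}{\ve}=0 .
\]
\end{theorem}

We do not compute $\chi$, and we do not prove convergence at almost every point of $X$. If $\eta$ is the eigenclass of an automorphism, the analogue of $\chi$ is the ratio of the metric entropy of $\vol$ to the topological entropy. That ratio is less than $1$ except in Kummer examples \cite{CDu,FT2}, and its positivity is a conjecture of Cantat and Tosatti (see \cite[Conj.~6.1]{Cao}). Theorem~\ref{rates} gives both inequalities for typical classes, but says nothing about eigenclasses, which have measure zero.

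\subsection{Proof outline}
Moving the K\"ahler class while fixing the complex structure defines an action of $\SO^0(1,19)$ on a moduli space of pointed Ricci-flat K3 surfaces. The number $\chi$ is a Lyapunov exponent of this action. There are four steps.
\begin{itemize}
\item \emph{Step 1:} We prove that $\chi<0.934$.
\item \emph{Step 2:} We show that $\chi>0$, with a uniform form of expansion, if the action is ergodic and preserves no measure on tangent lines.
\item \emph{Step 3:} We verify these two hypotheses.
\item \emph{Step 4:} We pass from almost every surface to the given surface $X$.
\end{itemize}

Step 1, in \S\ref{sec:upper}, combines a cohomological bound for the distortion with a dimension count. The K\"ahler class has $19$ directions in which to move, but the metric at a point has only $3$. Step 2, in \S\ref{sec:lower}, is a general statement about cocycles. For Step 3, in \S\ref{sec:degeneration}, we degenerate to a projective surface with two elliptic fibrations, on which a hypothetical invariant object leaves an impossible limit. Step 4, in \S\ref{sec:fixed}, is needed because the surfaces of interest, for instance all projective ones, form a null set in the moduli space.

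\medskip
\noindent\textbf{Comparison with earlier methods.}
Bounding the distortion of Ricci-flat metrics by an intersection number and Jensen's inequality is due to Filip--Tosatti \cite{FT2}. Ratner's theory was brought to K3 periods by Verbitsky \cite{Ver}. The use of elliptic fibrations to obtain ergodicity and positive exponents comes from Cantat \cite{Can} and Cantat--Dujardin \cite{CD2}. DeWitt--Dolgopyat \cite{DD} also use microlocal analysis to prove ergodicity from expansion. The passage to a fixed surface through random walks follows the strategy of Chaika--Eskin \cite{CE} for translation surfaces, where the counterpart of Step 1 is Forni's gap theorem \cite{For}.

\section{Preliminaries}

This section sets up the moduli space and the exponent. For the Torelli theorem, the surjectivity of the period map and the K\"ahler cone, see \cite[Ch.~VIII]{BHPV}.

\subsection{Comparing two Ricci-flat metrics}
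On any K3 surface, normalize the holomorphic $2$-form so that $\vol=\frac12\Omega\wedge\overline\Omega$ has mass one. K\"ahler classes of square one lie in hyperbolic $19$-space, with $\cosh\dist(\alpha,\alpha')=\alpha\cdot\alpha'$. Their Ricci-flat metrics satisfy $\omega_\alpha^2=\vol$.

At a point $x$, the eigenvalues of $\omega_{\alpha'}$ relative to $\omega_\alpha$ are therefore $e^{\pm d}$ for some $d=d(\omega_\alpha,\omega_{\alpha'})(x)\ge0$. This $d$ is the distance in the hyperbolic $3$-space of Hermitian forms on $T_xX$ with the given volume.

\begin{lemma}\label{jensen}
We have $\|d(\omega_\alpha,\omega_{\alpha'})\|_{L^2(\vol)}\le\dist(\alpha,\alpha')$.
\end{lemma}
\begin{proof}
Since $\omega_\alpha\wedge\omega_{\alpha'}=\cosh(d)\vol$, we get $\int\cosh(d)\,d\vol=\cosh\dist(\alpha,\alpha')$. Apply Jensen's inequality to the convex increasing function $s\mapsto\cosh\sqrt s$.
\end{proof}

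\subsection{The moduli space}\label{moduli}
Fix $(X,\kappa)$ as in the introduction. Put $\Lambda=H^2(X,\bZ)$ and $V=\Lambda\otimes\bR$. A \emph{root} is a vector of $\Lambda$ of square $-2$. Let $P\subset V$ be the plane spanned by the real and imaginary parts of $[\Omega]$, and $Q\subset P$ the span of its rational vectors. The assumption on the Picard number says that $\dim Q\le1$.

Choose an orthonormal basis $e_1,\dots,e_{22}$ of $V$ with $[\Omega]=e_1+ie_2$ and $\kappa=e_3$. If $Q\ne0$, rotate $\Omega$ so that $e_1\in Q$. We use the following groups.
\begin{itemize}
\item $G$ is the identity component of the pointwise stabilizer of $Q$ in $\SO(V)$. It is $\SO^0(3,19)$ or $\SO^0(2,19)$.
\item $\Gamma=G\cap\mathrm O(\Lambda)$ is a lattice, and $m$ is the Haar probability measure on $\Gamma\backslash G$.
\item $H\cong\SO^0(1,19)$ is the stabilizer of $e_1,e_2$ in $G$, and $K\cong\SO(19)$ is the stabilizer of $e_3$ in $H$.
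\item $a_t\in H$ is the boost in the plane of $e_3,e_4$.
\end{itemize}
For $h\in H$ write $|h|=\dist(e_3,he_3)$.

\subsubsection*{The surfaces}
Call $g\in G$ \emph{regular} if no root is orthogonal to all of $ge_1,ge_2,ge_3$. This is an open condition. For regular $g$ there is a unique marked K3 surface $X_g$ with period $\Omega_g=g(e_1+ie_2)$ and K\"ahler class $ge_3$. Let $\omega_g$ be its Ricci-flat metric. Replacing $g$ by $\gamma g$, with $\gamma\in\Gamma$, changes only the marking.

If $g$ is regular, so is $gh$ for almost every $h\in H$. For such $h$, a unique element $w$ of the Weyl group of $X_g$ moves $ghe_3$ into the K\"ahler cone of $X_g$. By the Torelli theorem, $w$ determines an isomorphism $X_{gh}\cong X_g$, and these isomorphisms are compatible with composition. We thus regard $\omega_{gh}$ as a metric on $X_g$. Among the points of a Weyl orbit, the one in a given chamber is the closest to every point of that chamber. So Lemma~\ref{jensen} gives
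\begin{equation}\label{L2}
\|d(\omega_g,\omega_{gh})\|_{L^2(X_g)}\le|h| .
\end{equation}

Let $G^*\subset G$ be the conull set of $g$ for which no root is orthogonal to $\Omega_g$. For $g\in G^*$ the marked surface depends only on $\Omega=\Omega_g$, and we also write it as $X_\Omega$. These periods form a conull subset $\cD^*$ of $\cD=G/H$.

Given $g\in G^*$ and $R>0$, the element $g'h$ is regular for all $g'$ near $g$ and all $|h|\le R$, so no wall is crossed. In a smooth trivialization of the Kuranishi family of $X_g$, the metrics $\omega_{g'h}$ then depend smoothly on $(g',h)$, by the implicit function theorem for the Monge--Amp\`ere equation. We refer to this as \emph{continuity at $G^*$}.

\subsubsection*{The action}
Let
\[
\cX=\Gamma\backslash\{(g,x):g\in G^*,\ x\in X_g\},
\]
with the probability measure $\mu$ obtained from $m$ and the fiberwise volumes. The group $H$ acts by $(g,x)h=(gh,x)$ and preserves $\mu$. The action lifts to the fiberwise tangent bundle $T\cX$, which is Hermitian for the metrics $\omega_g$. It also lifts to the fiber square $\cX^{(2)}$, whose points are triples $(g,x,x')$.

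Up to isomorphism these objects depend only on $(\Lambda,Q)$. Indeed, after changing the signs of the marking and of $\Omega$ if necessary, any two admissible triples $(e_1,e_2,e_3)$ lie in one $G$-orbit.

\subsection{Equidistribution in the base}
The following lemma is essentially in the erratum to \cite{Ver}.

\begin{lemma}
The orbit $\Gamma H$ is dense in $\Gamma\backslash G$.
\end{lemma}
\begin{proof}
By Ratner's theorem \cite{Rat}, its closure is $\Gamma L$ for a closed connected subgroup $H\subset L\subset G$ in which $\Gamma\cap L$ is a lattice. As an $H$-module,
$\mathfrak{so}(V)=\mathfrak h\oplus\mathfrak{so}(P)\oplus(P\otimes P^\perp)$.
The Lie algebra of $L$ meets the last summand in $W\otimes P^\perp$ for some subspace $W\subset P$. If $W=P$ we are done.

Otherwise put $W'=P\cap W^\perp$ and $L_1=\SO^0(W\oplus P^\perp)$. Then $L_1\subset L\subset\SO(W')\times L_1$. By Borel density, the commutator subgroup of $\Gamma\cap L$ is Zariski dense in $L_1$. Its fixed space is therefore $W'$, so $W'$ is rational. Hence $W'\subset Q$ and $L\supset G$.
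\end{proof}

Call a function on $\Gamma\backslash G$ \emph{tame} if it is bounded, Borel, and continuous at every point of $\Gamma\backslash G^*$.

\begin{proposition}\label{equi}
\begin{enumerate}
\item[(i)] Let $s_n$ be a product of $n$ independent elements of $H$, whose common law has compact support generating $H$ as a semigroup. Almost surely, $\frac1n\sum_{j<n}\psi(s_j)\to\int\psi\,dm$ for all tame $\psi$.
\item[(ii)] For almost every $k\in K$, $\frac1T\int_0^T\psi(ka_t)\,dt\to\int\psi\,dm$ for all tame $\psi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Tame functions are continuous $m$-almost everywhere, so it suffices to prove weak convergence of the empirical measures to $m$. Benoist--Quint \cite[\S1.1]{BQ} prove that, from every starting point, almost every trajectory of such a walk equidistributes in the closure of the $H$-orbit. This gives (i).

Shi \cite[Thm.~1.1]{Shi} proves the same for $\Gamma ua_t$, for almost every $u$ in the horospherical subgroup of $H$ expanded by $a_t$. Off a null set, $k\in K$ can be written $k=ub$ with $a_{-t}ba_t$ convergent as $t\to+\infty$, and $k\mapsto u$ preserves measure classes. This gives (ii).
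\end{proof}

\subsection{The exponent}\label{exponent}
We need the following setting twice. Let $H=\SO^0(1,k)$ with $k\ge2$, and let $K$, $a_t$, $|h|$ be as above. Suppose $H$ acts on the right on a standard probability space $(Z,\mu)$, preserving $\mu$. Suppose the action lifts to a measurable Hermitian bundle $E$ of rank two, by linear maps whose determinants have modulus one. For $0\ne v\in E_z$ put
\[
\beta(h,v)=\log\frac{|vh|^2}{|v|^2},\qquad d(h,z)=\max_v\beta(h,v).
\]
We call $E$ \emph{admissible} if $\|d(h,\cdot)\|_{L^2(\mu)}\le|h|$ for all $h$. By \eqref{L2}, $T\cX$ is admissible.

For an admissible bundle $K$ acts by isometries, so $\int d(h,z)\,d\mu=\Phi(|h|)$ for a subadditive function $\Phi$. Define
\[
\chi(E)=\lim_{t\to\infty}\Phi(t)/t,\qquad \chi=\chi(T\cX).
\]
A \emph{lift} of $\mu$ is a probability measure on $\bP E$ that projects to $\mu$. The lifts form a compact convex set, for the weak topology defined by functions that are continuous on fibers and dominated by a function in $L^1(\mu)$.

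We will use Moore's theorem \cite[\S2.2]{Zim}: if a connected noncompact simple Lie group with finite center acts ergodically on a probability space, then so does every noncompact closed subgroup.

\section{The upper bound}\label{sec:upper}

Lemma~\ref{jensen} alone gives $\chi\le1$. We improve this by averaging over the direction of motion.

\subsection{Counting dimensions}
\begin{proposition}\label{upper}
We have $\chi\le\frac{12155}{32768}\sqrt{19/3}<0.934$.
\end{proposition}
\begin{proof}
For $z=(g,x)\in\cX$, the map $hK\mapsto\omega_{gh}(x)$ sends hyperbolic $19$-space smoothly to hyperbolic $3$-space. Let $A_z\colon\bR^{19}\to\bR^3$ be its derivative at the base point. By \eqref{L2} and Fatou's lemma, $\int|A_zv|^2d\mu\le1$ for each unit vector $v$. Hence the Hilbert--Schmidt norm satisfies $\int\|A_z\|^2d\mu\le19$.

The distance between the ends of a path is at most its length. Since $a_t$ preserves $\mu$, this gives $\Phi(t)\le t\int|A_zv_0|\,d\mu$, where $v_0$ is the direction of $a_t$. Since $K$ preserves $\mu$ and is transitive on unit vectors,
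\[
\chi\le\int\bE_v|A_zv|\,d\mu,
\]
with $v$ uniform on $S^{18}$.

Let $r_1,r_2,r_3$ be the squared singular values of $A_z$. Then $\bE_v|A_zv|=\bE_v(r_1v_1^2+r_2v_2^2+r_3v_3^2)^{1/2}$ is a symmetric concave function of $(r_1,r_2,r_3)$. For a fixed sum it is largest when the $r_i$ are equal. Thus $\bE_v|A_zv|\le c\,\|A_z\|/\sqrt3$, where
\[
c=\bE_v(v_1^2+v_2^2+v_3^2)^{1/2}=\frac{17!!}{2^8\cdot 9!}=\frac{12155}{32768}.
\]
Finally $\int\|A_z\|\,d\mu\le\sqrt{19}$.
\end{proof}

\section{The lower bound}\label{sec:lower}

Throughout this section $E\to Z$ is admissible and the action of $H=\SO^0(1,k)$ on $Z$ is ergodic.

\subsection{Expansion on average}\label{walk}
Let $p$ be the normalized Haar measure on $\{|h|\le1\}$, and let $s_n=h_1\cdots h_n$ be the random walk with law $p$. Almost surely $|s_n|/n\to\ell$ for a constant $\ell\in(0,1]$. By Kingman's theorem, $d(s_n,z)/n$ converges almost surely and in $L^1$ to the constant
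\[
\lambda=\lim\tfrac1n\,\bE\,\Phi(|s_n|)=\ell\,\chi(E).
\]
Define
\[
F_N^-(z)=\frac1N\min_{v}\bE\,\beta(s_N,v),\qquad F_N^+(z)=\frac1N\,\bE\,d(s_N,z).
\]
Then $|F_N^-|\le F_N^+$, and $F_N^+\to\lambda$ in $L^1(\mu)$.

\begin{proposition}\label{expansion}
If $\mu$ has no $H$-invariant lift, then $\chi(E)>0$ and $F_N^-\to\lambda$ in $L^1(\mu)$.
\end{proposition}
\begin{proof}
By compactness there are $p$-stationary lifts. Ledrappier's invariance principle (\cite{Led}; see also \cite[\S7]{CD2}) states that, if the two Lyapunov exponents of the random product coincide, every stationary lift is invariant under $p$-almost every $h$. Such a lift is $H$-invariant, because a set of positive Haar measure generates $H$. Hence $\lambda>0$.

We claim that $\iint\beta\,dp\,d\nu=\lambda$ for every stationary lift $\nu$. The ergodic components of $\nu$ are again lifts, so we may assume $\nu$ ergodic. Then $\beta(s_n,v)/n$ converges almost surely to $\iint\beta\,dp\,d\nu$. By Oseledets' theorem the limit is $\lambda$ unless $v$ lies in the stable line, which is a function of $z$ and of the path. Since $v$ is independent of the path given $z$, the failure of the claim would make the stable line independent of the path. It would then be an $H$-invariant line field, giving an invariant lift. This proves the claim.

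Choose a measurable line field realizing the minimum in $F_N^-$, and let $\theta_N$ be the lift carried by its graph. Put $\nu_N=\frac1N\sum_{j<N}\bE\,(s_j)_*\theta_N$. The cocycle identity gives
\[
\int F_N^-\,d\mu=\iint\beta\,dp\,d\nu_N .
\]
Every limit point of $\nu_N$ is a stationary lift, so $\int F_N^-\,d\mu\to\lambda$. Since $F_N^-\le F_N^+$ and $F_N^+\to\lambda$ in $L^1$, the conclusion follows.
\end{proof}

\subsection{Restricting to a subgroup}
The next proposition is a strengthened converse.

\begin{proposition}\label{subgroup}
Suppose $\chi(E)>0$, and let $H'=\SO^0(1,k')\subset H$ be a standard subgroup with $k'\ge2$. Then $\mu$ has no $H'$-invariant lift.
\end{proposition}
\begin{proof}
We may assume $a_t\in H'$. By Moore's theorem $a_1$ is ergodic, so it has distinct Oseledets lines $E^s,E^u$ almost everywhere. Every $a_1$-invariant lift is carried by these two lines. For $h\in H'$ define a line field by $L_h(z)=E^s(zh)h^{-1}$.

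Let $B\subset H'$ be the stabilizer of the forward endpoint of the axis of $a_t$. For $b\in B$ the elements $b_n=a_{-n}ba_n$ are bounded. By admissibility and Borel--Cantelli, $d(b_n,za_n)=o(n)$ almost everywhere. Hence $L_b=E^s$, and so $L_{hb}=L_h$ for all $h$.

Let $w\in K\cap H'$ satisfy $wa_t=a_{-t}w$. Then $L_w=E^u$, so $L_{hw}\ne L_h$ almost everywhere. The Bruhat decomposition $H'=B\sqcup BwB$ now shows that $L_h\ne L_{h'}$ almost everywhere whenever $hB\ne h'B$.

An $H'$-invariant lift is carried by $L_h\cup L_{hw}$ for each $h\in H'$. Choose $h$ so that the four cosets $B,wB,hB,hwB$ are distinct. The lift is then carried by two disjoint sets, which is impossible.
\end{proof}

\section{Degenerating to a projective surface}\label{sec:degeneration}

We return to the notation of \S\ref{moduli} and carry out Step 3.

\subsection{The model surface}
Write $U$ for the hyperbolic plane and $E_8$ for the negative definite $E_8$ lattice. Every primitive vector of $\Lambda\cong U^3\oplus E_8^2$ is equivalent under $\mathrm O(\Lambda)$ to a vector of the first summand $U$. Hence $Q^\perp$ contains a copy of $U^2\oplus E_8^2$. Let $M\cong U(2)\oplus E_8(2)$ be its diagonal sublattice. It has signature $(1,9)$ and contains no roots.

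Choose $\Omega_0\in\cD$ very general among the periods orthogonal to $M$. Then $X_0=X_{\Omega_0}$ has N\'eron--Severi lattice $M$, and its K\"ahler cone is the positive cone. Put
\[
H_0=\SO^0(M_\bR)\subset G,\qquad \Gamma_0=\Gamma\cap H_0 .
\]
The group $\Gamma_0$ is a lattice in $H_0\cong\SO^0(1,9)$. By the Torelli theorem it acts on $X_0$ by automorphisms preserving $\vol$.

Fix a K\"ahler class $\kappa_0\in M_\bR$ of square one, and a negative definite plane $\Pi\subset M_\bR$ orthogonal to it. Let $H'\cong\SO^0(1,7)$ be the pointwise stabilizer of $\Pi$ in $H_0$. The group $H_0$ acts on the right on the probability spaces
\[
Z_r=\Gamma_0\backslash(H_0\times X_0^r).
\]
Give the fiberwise tangent bundle $E_0\to Z_1$ the metric $\omega_{h\kappa_0}(x)$ at the point $(h,x)$. By Lemma~\ref{jensen} it is admissible.

\begin{lemma}\label{model}
The group $H'$ acts ergodically on every $Z_r$. No nonzero $H'$-invariant measure on $\bP E_0$ projects to a measure bounded by that of $Z_1$.
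\end{lemma}
\begin{proof}
Two non-proportional primitive nef isotropic vectors of $M$ define distinct genus one fibrations $\pi_1,\pi_2$ of $X_0$. Each vector is fixed by a nontrivial unipotent element $f_i\in\Gamma_0$. We use the following description of parabolic automorphisms (\cite{Can}, \cite[\S3]{CD1}). After passing to an iterate, $f_i$ acts by translations on the smooth fibers of $\pi_i$. Locally over the base there are real analytic coordinates $(b,\theta)\in\bR^2\times\bR^2/\bZ^2$ in which
\[
f_i(b,\theta)=(b,\theta+\tau(b)),
\]
and $d\tau$ is invertible almost everywhere.

For almost every $(b_1,\dots,b_r)$, the translation by $(\tau(b_1),\dots,\tau(b_r))$ is ergodic on the product of the fibers. A $\Gamma_0$-invariant function on $X_0^r$ therefore factors through both $\pi_1^{\times r}$ and $\pi_2^{\times r}$. On a connected Zariski open set these two maps together give local coordinates, so the function is constant. Thus $H_0$ is ergodic on $Z_r$, and so is $H'$ by Moore's theorem.

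Where $d\tau$ is invertible, the iterates of $f_i$ send every complex line other than $\ker d\pi_i$ towards $\ker d\pi_i$. By Poincar\'e recurrence, a $\Gamma_0$-invariant lift of $\vol$ is carried by both line fields $\ker d\pi_1$ and $\ker d\pi_2$. These differ almost everywhere, so no such lift exists. Equivalently, $\bP E_0$ carries no $H_0$-invariant lift.

Proposition~\ref{expansion} gives $\chi(E_0)>0$, and Proposition~\ref{subgroup} then excludes $H'$-invariant lifts. By ergodicity, a measure as in the statement would be a multiple of such a lift.
\end{proof}

\subsection{Approaching the model}\label{approach}
Fix a smooth trivialization of the Kuranishi family of $X_0$. For $\Omega\in\cD^*$ near $\Omega_0$ it identifies $X_\Omega$ with $X_0$ as a smooth manifold. The complex structures and volume forms converge smoothly as $\Omega\to\Omega_0$.

Each $\gamma\in\Gamma_0$ extends to the Kuranishi family. By the Torelli theorem, this extension restricts to the change of marking $X_\Omega\to X_{\gamma\Omega}$. The latter thus becomes a diffeomorphism $\gamma_\Omega$ of $X_0$, and
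\begin{equation}\label{smooth}
\gamma_\Omega\to\gamma\quad\text{in }C^\infty\text{ as }\Omega\to\Omega_0 .
\end{equation}

\begin{lemma}\label{sequence}
Let $\cD_1\subset\cD^*$ be conull. There are periods $\Omega_j\to\Omega_0$, fixed by $H'$, such that $h\Omega_j\in\cD_1$ for almost every $h\in H_0$.
\end{lemma}
\begin{proof}
By Fubini's theorem the last property holds for almost every period, and it is $H_0$-invariant. So we can choose $\Omega_j\to\Omega_0$ with this property, such that the $M_\bR$-components of $\operatorname{Re}\Omega_j$ and $\operatorname{Im}\Omega_j$ lie in planes converging to $\Pi$. After applying elements of $H_0$ that tend to the identity, these components lie in $\Pi$.
\end{proof}

Since $H_0$ fixes $\Omega_0$, we have $h\Omega_j\to\Omega_0$ locally uniformly in $h\in H_0$. An object attached to $X_{h\Omega_j}$ can therefore be viewed on $X_0$ for large $j$. Where $h\Omega_j$ is outside the Kuranishi neighborhood, we set it equal to zero.

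\subsection{Passing to the limit}
\begin{theorem}\label{ergodic}
The measure $\mu$ has no $H$-invariant lift to $\bP T\cX$. Moreover, $H$ acts ergodically on $\cX^{(2)}$, and hence on $\cX$.
\end{theorem}
\begin{proof}
\emph{No invariant lift.} An invariant lift disintegrates into a measurable $\Gamma$-equivariant family of lifts $\nu_\Omega$ of $\vol$ to $\bP TX_\Omega$, defined on a conull set $\cD_1$. Take $\Omega_j$ from Lemma~\ref{sequence}. View $\nu_{h\Omega_j}$ as a measure on the compact bundle of real $2$-planes tangent to $X_0$. Along a subsequence, these families converge weak-$*$, as functions of $h\in H_0$, to a family $\nu_h$.

Each $\nu_h$ is carried by the complex lines of $X_0$ and projects to $\vol$. The family is right $H'$-invariant because $H'$ fixes $\Omega_j$. It is $\Gamma_0$-equivariant by \eqref{smooth}. It thus defines an $H'$-invariant lift on $\bP E_0$, contradicting Lemma~\ref{model}.

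\smallskip
\emph{Ergodicity.} An invariant subset of $\cX^{(2)}$ is a measurable $\Gamma$-equivariant family of sets $S_\Omega\subset X_\Omega^2$. By Moore's theorem on $\Gamma\backslash G$, their volume is a constant $c$. Take $\Omega_j$ from Lemma~\ref{sequence}, put $Y=X_0^2$, and let
\[
u_j(h)=\mathbf 1_{S_{h\Omega_j}}-c\in L^\infty(Y).
\]
Then $|u_j(h)|\le1$. For almost every $h$, we have $\int u_j(h)\to0$ and $\|u_j(h)\|_2^2\to c(1-c)$. We must show that $c(1-c)=0$.

Any weak-$*$ limit of the functions $u_j(h)(y)\,u_j(h)(y')$ on $H_0\times Y^2$ is an $H'$-invariant function on $Z_4$, by \eqref{smooth}. By Lemma~\ref{model} it is constant. The constant is zero because $\int u_j(h)\to0$. Thus $\langle u_j(h),\phi\rangle\to0$ in $L^2_{\rm loc}(H_0)$ for each $\phi\in L^2(Y)$, and therefore
\begin{equation}\label{compact}
\langle Cu_j(h),u_j(h)\rangle\to0\quad\text{in }L^1_{\rm loc}(H_0)
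\end{equation}
for every compact operator $C$ on $L^2(Y)$.

We next form the microlocal defect measures of Tartar and G\'erard \cite{Tar,Ger}, with $h$ as a parameter. For a smooth function $b$ on the cosphere bundle $S^*Y$, let $\Op(b)$ be a pseudodifferential operator of order zero with principal symbol $b$. It is unique up to a compact operator. If $b>0$, it has the form $A^*A$ up to a compact operator. By \eqref{compact} and a diagonal argument, there is a subsequence and a measurable family of positive measures $\tau_h$ on $S^*Y$ such that
\[
\langle\Op(b)u_j(h),u_j(h)\rangle\longrightarrow\int b\,d\tau_h\qquad\text{weak-$*$ in }L^\infty(H_0).
\]
Taking $b$ to be a function on $Y$ shows that $\tau_h$ has mass $c(1-c)$, and that its projection to $Y$ is at most $\vol\otimes\vol$.

The family $\tau_h$ is right $H'$-invariant. To see that it is $\Gamma_0$-equivariant, note that $u_j(h)$ is the pullback of $u_j(\gamma h)$ by $\gamma_{h\Omega_j}\times\gamma_{h\Omega_j}$. The conjugate of $\Op(b)$ by a diffeomorphism depends continuously on the diffeomorphism, from the $C^\infty$ topology to the operator norm. This follows from the change of variables formula and $L^2$ boundedness \cite[\S18.1]{Hor}. So by \eqref{smooth} we may replace $\gamma_{h\Omega_j}$ by $\gamma$ in the limit. Conjugation by $\gamma$ transports the principal symbol, up to a compact error that vanishes by \eqref{compact}. This is the required equivariance.

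Write a point of $S^*Y$ as a pair of real covectors $(\xi_1,\xi_2)$ on $X_0$, up to scale. Where $\xi_1\ne0$, send it to the unique complex line contained in $\ker\xi_1$. This pushes the corresponding part of $(\tau_h)$ to an $H'$-invariant measure on $\bP E_0$, whose projection is bounded by the measure of $Z_1$. By Lemma~\ref{model} that part vanishes. The same holds where $\xi_2\ne0$. Hence $\tau_h=0$ and $c(1-c)=0$.
\end{proof}

Together with Propositions~\ref{upper} and~\ref{expansion}, this proves that $0<\chi<0.934$.

\section{The given surface}\label{sec:fixed}

Recall that $X=X_g$ for $g=1$. For a nef class $\eta$ with $\eta^2=0$ and $\eta\cdot\kappa=1$, the classes
\[
\kappa_t=e^{-t}\kappa+\sinh(t)\,\eta
\]
form a unit speed geodesic ray in the K\"ahler cone. We have
\begin{equation}\label{time}
\eta+\ve\kappa=\kappa_t/\sinh t\qquad\text{for }\ve=2/(e^{2t}-1).
\end{equation}

\subsection{The collapsing rates}
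\begin{proof}[Proof of Theorem~\ref{rates}]
Let $s_n$ be the walk of \S\ref{walk} on $H$, and $\lambda=\ell\chi$. Almost surely all $s_n$ are regular, so the $\omega_{s_n}$ are metrics on $X$. We first show that almost surely
\begin{equation}\label{walklimit}
\tfrac1n\,d(\omega_\kappa,\omega_{s_n})\to\lambda\quad\text{in }L^1(X).
\end{equation}

The formulas defining $F_N^\pm(g,x)$ make sense for every regular $g$. Put
\[
D_N(g)=\int_{X_g}\bigl(|F_N^--\lambda|+|F_N^+-\lambda|\bigr)\,d\vol,
\]
and $D_N=0$ at other points. By \eqref{L2} and continuity at $G^*$, the function $D_N$ is tame. By Theorem~\ref{ergodic} and Proposition~\ref{expansion}, $\int D_N\,dm\to0$.

Fix $N$ and a measurable nowhere zero vector field $v$ on $X$. Put $g_j=s_{jN}$, and define random functions on $X$ by
\[
\beta_j=\log\frac{|v|^2_{\omega_{g_{j+1}}}}{|v|^2_{\omega_{g_j}}},\qquad d_j=d(\omega_{g_j},\omega_{g_{j+1}}).
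\]
Both have $L^2(X)$ norm at most $N$, and
\[
\sum_{j<n}\beta_j\le d(\omega_\kappa,\omega_{g_n})\le\sum_{j<n}d_j .
\]
Given the first $jN$ steps, the conditional expectation of $\beta_j$ is at least $NF_N^-(g_j,\cdot)$. That of $d_j$ equals $NF_N^+(g_j,\cdot)$. The strong law for bounded martingale differences in the Hilbert space $L^2(X)$ gives, almost surely,
\[
\frac1n\sum_{j<n}F_N^-(g_j,\cdot)-o(1)\le\frac{d(\omega_\kappa,\omega_{g_n})}{nN}\le\frac1n\sum_{j<n}F_N^+(g_j,\cdot)+o(1),
\]
where the errors tend to zero in $L^2(X)$. Proposition~\ref{equi}(i), applied to $p^{*N}$, now yields
\[
\limsup_n\Bigl\|\frac{d(\omega_\kappa,\omega_{g_n})}{nN}-\lambda\Bigr\|_{L^1}\le\lim_n\frac1n\sum_{j<n}D_N(g_j)=\int D_N\,dm .
\]
Intermediate times change the distance by at most $N$ in $L^2$. Letting $N\to\infty$ proves \eqref{walklimit}.

Almost surely $s_n\kappa$ converges to a point $\eta$ of the sphere at infinity, and $\dist(s_n\kappa,\kappa_{\ell n})=o(n)$ for the ray towards $\eta$ \cite{Kai}. The law of $\eta$ is $K$-invariant, so it is Lebesgue measure. When $\eta$ is nef, \eqref{L2} gives $\|d(\omega_{s_n},\omega_{\kappa_t})\|_{L^2}=o(t)$ for $n=\lfloor t/\ell\rfloor$. Hence, for almost every nef $\eta$,
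\[
\tfrac1t\,d(\omega_\kappa,\omega_{\kappa_t})\to\chi\quad\text{in }L^1(X).
\]

By \eqref{time}, $\log\sigma_\ve^\pm=-t\pm d(\omega_\kappa,\omega_{\kappa_t})+O(1)$ and $\log\ve=-2t+O(1)$. This gives the stated limits. The assertion on the dependence of $\chi$ was noted at the end of \S\ref{moduli}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{singular}]
Let $T$ be a closed positive current in $\eta$. Its absolutely continuous part $T_{\rm ac}$ satisfies $0\le T_{\rm ac}\le T$. Taking eigenvalues relative to $\omega_\kappa$, we get
\[
\int_X\sigma_\ve^-\,T_{\rm ac}\wedge\omega_\kappa\le\int_XT\wedge\omega_\ve=\ve .
\]
Since $\chi<1$, Theorem~\ref{rates} shows that $\sigma_\ve^-/\ve\to\infty$ in measure. Fatou's lemma forces $T_{\rm ac}=0$.
\end{proof}

\subsection{The curvature}
\begin{proof}[Proof of Theorem~\ref{curvature}]
For regular $g$ write $c_2(\omega_g)=24\rho_g\vol$, so that $\rho_g\ge0$ and $\int\rho_g=1$. For $L>1$ put
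\[
u_g=\min(\rho_g,L)-\int\min(\rho_g,L),\qquad e_L(g)=\int(\rho_g-L)_+ .
\]
Then $\|\rho_g-1-u_g\|_{L^1}\le2e_L(g)$, and $\int e_L\,dm\to0$ as $L\to\infty$. For $n\ge1$ define
\[
R_n(g)=\Bigl(\frac1{n^2}\sum_{0\le i,j<n}\langle u_{ga_i},u_{ga_j}\rangle^2\Bigr)^{1/2}.
\]
Extended by zero where undefined, $e_L$ and $R_n$ are tame.

The function $f(g,x,x')=u_g(x)u_g(x')$ on $\cX^{(2)}$ has mean zero. By Theorem~\ref{ergodic} and Moore's theorem, $a_1$ is ergodic on $\cX^{(2)}$. The mean ergodic theorem gives
\[
\int R_n^2\,dm=\Bigl\|\frac1n\sum_{i<n}f\circ a_i\Bigr\|_{L^2(\cX^{(2)})}^2\longrightarrow0 .
\]
The operator norm of a Gram matrix is at most its Hilbert--Schmidt norm. So every real $\varphi\in L^\infty(X_g)$ satisfies
\[
\frac1n\sum_{i<n}\langle\varphi,u_{ga_i}\rangle^2\le\|\varphi\|_{L^2}^2\,R_n(g).
\]

Write $\kappa_t=ka_te_3$ with $k\in K$. For almost every nef $\eta$, we may choose $k$ satisfying Proposition~\ref{equi}(ii). Apply the last inequality with $g=ka_t$, take square roots, and average over $t$. This gives
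\[
\limsup_{T\to\infty}\frac1T\int_0^T|\langle\varphi,\rho_{ka_t}-1\rangle|\,dt\le\|\varphi\|_{L^\infty}\Bigl(\int R_n^{1/2}\,dm+2\int e_L\,dm\Bigr).
\]
Letting $n\to\infty$ and then $L\to\infty$ shows that the left side is zero. Chern forms are unchanged by scaling the metric, and $|d\ve/\ve|=(2+O(e^{-2t}))\,dt$ by \eqref{time}. The theorem follows.
\end{proof}

\end{document}
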